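\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\setR}{\mathbb{R}}
\newcommand{\setC}{\mathbb{C}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{An exponential resonance-free region\\ for anisotropic elastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
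\noindent
By a theorem of Burq, the resonances of a smooth acoustic obstacle approach the real axis at most exponentially fast.
Its known extensions rest on Carleman estimates, which are not available for general anisotropic elasticity.
We prove the theorem for three-dimensional elastic waves in piecewise homogeneous media with arbitrary stiffness tensors, including an anisotropic background.
Rigid obstacles, cavities and nested inclusions are allowed, their boundaries need only be of class $C^{1,\alpha}$, and no assumption is made on trapping or on the slowness surfaces.
The exponential rate is optimal.
It follows that the local energy decays logarithmically, and that one fixed radial perfectly matched layer is exponentially accurate at all high frequencies.
For Lipschitz obstacles we obtain a resonance-free region with a power of the frequency in the exponent.
The proof combines radial complex scaling with a weighted maximum principle that takes the place of boundary Carleman estimates.
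\end{abstract}

\section{Introduction}\label{sec:intro}

Resonances are the complex frequencies at which an open system oscillates without being driven.
They are commonly computed by complex scaling, known in numerical analysis as the perfectly matched layer (PML) method.
Anisotropy has long been a weak spot of this technique, since Cartesian layers can amplify the waves they should absorb \cite{BFJ}.
Halla \cite{Halla} showed that a radial scaling gives convergent approximations of the resonances of the anisotropic scalar wave equation, and named anisotropic elasticity as a next goal.
The scalar time-dependent problem is studied in \cite{HKW}.

Convergence theorems of this kind hold on compact sets of frequencies.
To go further one has to know how close to the real axis the resonances can come, and how large the resolvent can be.
The same information determines how long a scatterer can store energy.
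For the scalar wave equation outside a smooth obstacle the answer is due to Burq \cite{Burq}: whatever the trapping, the distance to the real axis is at least $e^{-C|\omega|}$ and the cut-off resolvent is at most $e^{C|\omega|}$.
Bellassoued extended this to isotropic elasticity \cite{Bel00} and to scalar transmission problems \cite{Bel03}, and Shapiro to Lipschitz wave speeds \cite{Shapiro}.
Galkowski, Lafontaine and Spence \cite{GLS} showed that the exponential growth rate of the resolvent tells how wide a PML for the Helmholtz equation should be at high frequency.
For anisotropic elasticity the meromorphic continuation of the resolvent is classical \cite{IS}, and surface waves can produce resonances which converge to the real axis \cite{KN}.
We know of no lower bound for their distance from it.

There are two obstructions.
Far from the scatterer, the known proofs use the radial structure of the Laplacian, whereas anisotropic slowness surfaces can be non-convex and singular.
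Near the scatterer, they use Carleman estimates up to the boundary.
For a general stiffness tensor the complex characteristic roots cross and branch, which is the situation in which Carleman's method can break down \cite{Plis}.
Even in the plane, the unique continuation theorem of \cite{NW} needs generic assumptions.
Analyticity helps in the interior of a homogeneous material, but it is lost at a boundary which is not analytic.

In this article we overcome both obstructions.
Let $\cL=-\varrho^{-1}\div\sC\epsilon(\cdot)$, where the density $\varrho$ and the stiffness tensor $\sC$ are constant between finitely many disjoint closed $C^{1,\alpha}$ surfaces, some of which may bound rigid obstacles or cavities.
Theorem~\ref{thm:main} states that the continuation of the cut-off resolvent has no poles and satisfies
\begin{align*}
\|1_{B_R}(\cL-\omega^2)^{-1}1_{B_R}\|\leq e^{C(1+|\omega|)}
\qquad\text{for}\quad |\Im\omega|\leq e^{-C(1+|\Re\omega|)}.
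\end{align*}
The region cannot be improved in general, because an analytic cavity in an isotropic solid has resonances exponentially close to the real axis \cite{Vodev97}.
To our knowledge the result for $C^{1,\alpha}$ surfaces is new for isotropic elasticity as well.
For a Lipschitz obstacle in a homogeneous medium, which is the geometry of \cite{Halla}, we obtain the same statement with the exponents raised to a power $p\geq1$.

The first obstruction is removed by radial complex scaling.
We continue an outgoing solution around a full circle in the radial variable and conclude that a wave which radiates almost no energy is very small outside a ball (Lemma~\ref{lem:rellich}).
The second is removed by a three-lines estimate which holds regardless of the multiplicities of the roots (Lemma~\ref{lem:flat}).
It loses only an arbitrarily small fraction of the exponent, and the loss is polynomially related to the lateral size of the region.
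Near a $C^{1,\alpha}$ surface these losses are summable over the dyadic distances.
This gives a weighted maximum principle (Lemma~\ref{lem:max}), and the boundary and transmission conditions then enter only through an energy estimate.
The scheme of propagating smallness from infinity to the scatterer is that of \cite{Burq}, which builds on \cite{LR}.
In Lemma~\ref{lem:flat} we combine the Gaussian localization of analytic microlocal analysis \cite{Sj} with the choice of contours familiar from proofs of the Malgrange--Ehrenpreis theorem.

Section~\ref{sec:problem} introduces the resonance problem and the cut-off resolvent.
Section~\ref{sec:scaling} contains the estimate at infinity and Section~\ref{sec:surface} the estimate at boundaries and interfaces.
The main theorem and the decay of the local energy follow in Section~\ref{sec:main}.
In Section~\ref{sec:pml} we apply the theorem to the truncated radial PML, and Section~\ref{sec:conclusion} concludes.

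\section{The resonance problem and the cut-off resolvent}\label{sec:problem}

Let $B_r(x)\subset\setR^3$ denote open balls and $B_r:=B_r(0)$.
Let $\Omega\subset\setR^3$ be a connected Lipschitz domain with compact, possibly empty, complement, and put $\Omega_r:=\Omega\cap B_r$.
A stiffness tensor is a real, symmetric, positive definite linear map on the symmetric $3\times3$ matrices, extended by zero to the skew matrices.
We write $\epsilon(u):=\frac12(\nabla u+\nabla u^\top)$ and $x\odot y:=\frac12(xy^\top+yx^\top)$.
The products ``$\cdot$'' and ``$:$'' are bilinear.
We work under one of the following assumptions.

\begin{assumption}\label{ass:smooth}
There are finitely many pairwise disjoint compact connected surfaces without boundary, of class $C^{1,\alpha}$ with $0<\alpha\leq1$.
Some of them form $\partial\Omega$, and the others, called interfaces, lie in $\Omega$.
The stiffness tensor $\sC$ and the density $\varrho>0$ are constant on each component of the complement of the interfaces in $\Omega$.
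\end{assumption}

\begin{assumption}\label{ass:lip}
The stiffness tensor $\sC$ and the density $\varrho>0$ are constant on $\Omega$, and there are no interfaces.
\end{assumption}

We call these components materials.
The unbounded one is $D_0$, and we normalize $\varrho=1$ on it.
Let $V\subset H^1(\Omega;\setC^3)$ consist of the functions which vanish on a fixed measurable part of $\partial\Omega$.
The remaining part is traction-free.
Let
\begin{align*}
a(u,u'):=\int_\Omega\sC\epsilon(u):\overline{\epsilon(u')}\dd x,\qquad
\langle u,u'\rangle:=\int_\Omega\varrho\,u\cdot\overline{u'}\dd x,\qquad\|u\|^2:=\langle u,u\rangle.
\end{align*}
By Korn's inequality $a$ is closed on $V$, and it defines a self-adjoint operator $\cL\geq0$.
We say that $u$ solves
\begin{align}\label{eq:pde}
(\cL-\omega^2)u=f
\end{align}
if $\chi u\in V$ for all $\chi\in C_c^\infty(\setR^3)$ and $a(u,u')-\omega^2\langle u,u'\rangle=\langle f,u'\rangle$ for all $u'\in V$ of bounded support.
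For real $\chi\in C_c^\infty(\setR^3)$ the product rule gives
\begin{align}\label{eq:ims}
a(\chi u,\chi u)=\Re a(u,\chi^2u)+\int_\Omega\sC(u\odot\nabla\chi):\overline{(u\odot\nabla\chi)}\dd x.
\end{align}
With the inequalities of Korn and Sobolev it follows that solutions of \eqref{eq:pde} satisfy
\begin{align}\label{eq:cacc}
\|\nabla(\chi u)\|+\|\chi u\|_{L^6(\Omega)}\leq C\big((1+|\omega|)\|\chi u\|+\||\nabla\chi|u\|+\|\chi f\|\big).
\end{align}

We fix $R$ such that $\setR^3\setminus D_0\subset B_{R-3}$, and a smooth function $\theta$ with values in $[0,1]$ which is $0$ on $B_{R-2}$ and $1$ outside $B_{R-1}$.
Sources $f$ always belong to $L^2(\Omega_R)$ and are extended by zero.
We also fix $k_0>0$.
Constants $C,c>0$ may change from line to line and depend on the medium, $R$, $\theta$ and $k_0$, but never on the frequency.
For $k\geq k_0$ we freely absorb factors $Ck^C$ into $e^{Ck}$.

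\subsection{Homogeneous materials}

For a material $D$ let $\cL_D$ be the operator on $\setR^3$ with the constant coefficients of $D$, and $\cL_0:=\cL_{D_0}$.
Its symbol $\Gamma(\xi)$, given by $\Gamma(\xi)y=\varrho^{-1}\sC(y\odot\xi)\xi$, is real, symmetric and positive definite for $\xi\in\setR^3\setminus\{0\}$.

\begin{lemma}\label{lem:analytic}
There are $C,c_0>0$ and $\kappa\in(0,1)$ such that the following holds for $\omega\in\setC$ and $r>0$.
Let $(\cL_D-\omega^2)v=0$ in $B_r(x)$ and $M:=\sup_{B_r(x)}|v|$. Then
\begin{align}\label{eq:interior}
|v(x)|\leq C(r^{-1}+|\omega|)^{3/2}\|v\|_{L^2(B_r(x))},\quad
|\partial^\gamma v(x)|\leq(C|\gamma|/r+C|\omega|)^{|\gamma|}M.
\end{align}
The Taylor series at $x$ extends $v$ holomorphically, with
\begin{align}\label{eq:ext}
|v(x+\zeta)|\leq Ce^{C|\omega||\zeta|}M,\qquad\zeta\in\setC^3,\ |\zeta|\leq c_0r.
\end{align}
If the equation holds in $B_{3r}(x)$, then
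\begin{align}\label{eq:three}
\sup_{B_{2r}(x)}|v|\leq Ce^{C|\omega|r}\Big(\sup_{B_r(x)}|v|\Big)^\kappa\Big(\sup_{B_{3r}(x)}|v|\Big)^{1-\kappa}.
\end{align}
\end{lemma}
\begin{proof}
Interior elliptic estimates on a ball of radius $\min(r,1/|\omega|)$ give the first bound in \eqref{eq:interior} and $|\nabla v(x)|\leq C(r^{-1}+|\omega|)M$.
Derivatives of $v$ solve the same equation, so $|\gamma|$ applications with radius $r/|\gamma|$ give the second bound.
Hence $v$ is analytic, and its Taylor series is dominated by $M\sum_n\big((C|\zeta|/r)^n+(C|\omega||\zeta|)^n/n!\big)$.
This is \eqref{eq:ext}.
For a unit vector $e$ the function $z\mapsto v(x+ze)$ is thus holomorphic and bounded by $Ce^{C|\omega|r}\sup_{B_{3r}(x)}|v|$ in the complex $c_0r$-neighborhood of $[-2r,2r]$.
The two-constants theorem in this neighborhood, slit along $[-r,r]$, gives \eqref{eq:three}.
\end{proof}

Let $S(n):=\Gamma(n)^{-1/2}$ for $n$ in the unit sphere $\mathbb{S}^2$.
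We use the fundamental solution of Wang and Achenbach \cite{WA},
\begin{align}\label{eq:green}
G^D_\omega(x):=G^D_0(x)+\frac{i\omega}{16\pi^2}\int_{\mathbb{S}^2}S(n)^3e^{i\omega|n\cdot x|S(n)}\dd n.
\end{align}
Here $G_0^D(x):=\frac1{8\pi^2}\int_{\mathbb{S}^2}S(n)^2\delta(n\cdot x)\dd n$ is real, even, homogeneous of degree $-1$ and smooth away from the origin.
The formula results from the plane wave decomposition $\delta(x)=-\frac1{8\pi^2}\int_{\mathbb{S}^2}\delta''(n\cdot x)\dd n$ and the fundamental solution $\frac i{2\omega}Se^{i\omega|t|S}$ of $-\Gamma(n)\partial_t^2-\omega^2$.
It is entire in $\omega$, and for $\Im\omega>0$ it is the kernel of $(\cL_D-\omega^2)^{-1}$.
We abbreviate $G_\omega:=G_\omega^{D_0}$.

\begin{lemma}\label{lem:green}
We have $G^D_\omega(rx)=r^{-1}G^D_{\omega r}(x)$ for $r>0$, and
\begin{align}\label{eq:Gbound}
|G^D_\omega(x)|\leq C|x|^{-1}+C|\omega|e^{C\max(0,-\Im\omega)|x|}.
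\end{align}
For each $\varepsilon>0$ there are $C,c>0$ such that
\begin{align}\label{eq:Gdecay}
|G^D_\omega(x)|\leq C|x|^{-1}e^{-c|\omega||x|}\qquad\text{if }\Im\omega\geq\varepsilon|\omega|.
\end{align}
\end{lemma}
\begin{proof}
The first two claims are read off from \eqref{eq:green}.
For the last one we may assume $|\omega|=1$ by scaling.
Then $|(\Gamma(\xi+i\eta)-\omega^2)^{-1}|\leq C(1+|\xi|)^{-2}$ for real $\xi,\eta$ with $|\eta|\leq c$.
By the theorems of Cauchy and Plancherel, $e^{\eta\cdot x}G^D_\omega$ is bounded in $L^2(\setR^3)$ for these $\eta$.
Now use \eqref{eq:interior} for $|x|\geq1$ and \eqref{eq:Gbound} for $|x|\leq1$.
\end{proof}

\subsection{Outgoing solutions}

Let $Q:=\cL_0\theta-\theta\cL_0$.
This is a first order operator with coefficients supported in $\{R-2\leq|x|\leq R-1\}$.
The next definition is a volume form of the radiation condition used in \cite{Halla}.

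\begin{definition}\label{def:out}
A solution $u$ of \eqref{eq:pde} is outgoing if $\theta u=G_\omega*(\theta f+Qu)$.
We call $\omega\in\setC$ a resonance if there is an outgoing solution $u\neq0$ with $f=0$.
\end{definition}

For $\Im\omega>0$ let $\cR(\omega)$ be the compression of $(\cL-\omega^2)^{-1}$ to $L^2(\Omega_R)$.
Let $\cR_0(\omega)\colon L^2(B_R)\to H^2(B_R)$ be the convolution with $G_\omega$, which is entire in $\omega$.
The following lemma is standard.
We include the proof because we need the identity \eqref{eq:vodev}, which is due to Vodev \cite{Vodev14}.

\begin{lemma}\label{lem:cont}
The family $\cR(\omega)\colon L^2(\Omega_R)\to H^1(\Omega_R)$ extends meromorphically to $\setC$.
Its poles are the resonances, and $0$ is not one of them.
If $\omega$ is not a pole, then $\cR(\omega)f$ is the restriction of an outgoing solution of \eqref{eq:pde}.
If neither $\omega$ nor $\mu$ is a pole, then
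\begin{align}\label{eq:vodev}
\cR(\omega)(I+\cK)=\cR(\mu)+\theta Y,
\end{align}
where $Y:=(\cR_0(\omega)-\cR_0(\mu))(\theta+Q\cR(\mu))$ and $\cK:=QY-(\omega^2-\mu^2)(1-\theta^2)\cR(\mu)$.
\end{lemma}
\begin{proof}
For $\Im\omega>0$ write $P_\omega:=(\cL-\omega^2)^{-1}$ and $P^0_\omega:=(\cL_0-\omega^2)^{-1}$. Then
\begin{align*}
P_\omega\theta=(\theta-P_\omega Q)P_\omega^0,\qquad\theta P_\omega=P_\omega^0(\theta+QP_\omega).
\end{align*}
Insert these into $P_\omega-P_\mu=(\omega^2-\mu^2)P_\omega\big((1-\theta^2)+\theta^2\big)P_\mu$ and use the resolvent identity for $P^0$.
This gives \eqref{eq:vodev} in the upper half-plane.
For fixed $\mu$ the operator $\cK$ is compact on $L^2(\Omega_R)$, entire in $\omega$ and zero at $\omega=\mu$.
The analytic Fredholm theorem yields the continuation.
The identity \eqref{eq:vodev}, the equation in $\Omega_R$ and the relation $\theta u=\cR_0(\omega)(\theta f+Qu)$ for $u=\cR(\omega)f$ all persist.
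The last of these extends $u$ to an outgoing solution.

At a pole, the leading Laurent coefficient therefore provides a nonzero outgoing solution with $f=0$.
Conversely, let $u$ be an outgoing solution with $f=0$ at a point $\omega_0$ which is not a pole.
Put $u_\omega:=(1-\theta^2)u+\theta\,G_\omega*Qu$ and $f_\omega:=(\cL-\omega^2)u_\omega$.
Then $f_\omega\in L^2(\Omega_R)$ is entire and $f_{\omega_0}=0$.
The identity $u_\omega|_{\Omega_R}=\cR(\omega)f_\omega$ continues from the upper half-plane to $\omega_0$.
So $u=0$ in $\Omega_R$, and hence everywhere.

Finally, an outgoing solution with $\omega=0$ and $f=0$ is $O(1/|x|)$.
With cut-offs $\chi(x/r)$ and $r\to\infty$, \eqref{eq:ims} shows $\epsilon(u)=0$.
Thus $u$ is a rigid motion which tends to zero, that is $u=0$.
\end{proof}

For real $k\geq k_0$ we call $(k,f,u)$ a \emph{normalized solution} if $u$ is an outgoing solution of \eqref{eq:pde} with $\omega=k$, $\|u\|_{L^2(\Omega_R)}=1$ and $\|f\|\leq1$.
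We associate with it the functions
\begin{align*}
g:=\theta f+Qu,\qquad v:=u-G_k^D*(1_Df)\quad\text{in each material }D.
\end{align*}
Then $(\cL_D-k^2)v=0$ in $D$, and \eqref{eq:cacc} and \eqref{eq:Gbound} give
\begin{align}\label{eq:apriori}
\|u-v\|_{L^\infty(\Omega)}\leq Ck\|f\|,\qquad\|g\|\leq Ck,\qquad\sup_{|x|\geq R}|u(x)|\leq Ck^2.
\end{align}

\section{Radial complex scaling and the radiated energy}\label{sec:scaling}

Let $R_1:=4R/c_0$, where we may assume $c_0\leq1$.

\begin{lemma}\label{lem:rellich}
Let Assumption~\ref{ass:smooth} or \ref{ass:lip} hold.
There is $m_0$ such that every normalized solution with $\|f\|\leq e^{-2mk}$ and $m\geq m_0$ satisfies
\begin{align*}
|u(x)|\leq e^{-m^{1/3}k}\qquad\text{for }2R_1\leq|x|\leq3R_1.
\end{align*}
\end{lemma}
\begin{proof}
We first compare the outgoing and the incoming field of $g$.
Integration by parts gives
\begin{align*}
\Im\langle Qu,\theta u\rangle=-2\Im\int_\Omega\theta\,\sC\epsilon(u):\overline{u\odot\nabla\theta}\dd x=\Im a(u,(1-\theta^2)u).
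\end{align*}
By \eqref{eq:pde} the right hand side equals $\Im\langle f,(1-\theta^2)u\rangle$.
Since $\theta u=G_k*g$, it follows that $\Im\langle g,G_k*g\rangle=\Im\langle f,u\rangle$.
Put $H:=(G_k-G_{-k})*g$ and $\tilde g(n):=\int e^{-ik(n\cdot y)S(n)}g(y)\dd y$.
From \eqref{eq:green} and $S(-n)=S(n)$ we obtain
\begin{align*}
H(x)&=\frac{ik}{8\pi^2}\int_{\mathbb{S}^2}S(n)^3e^{ik(n\cdot x)S(n)}\tilde g(n)\dd n,\\
2i\Im\langle G_k*g,g\rangle&=\int H\cdot\overline g\dd x=\frac{ik}{8\pi^2}\int_{\mathbb{S}^2}|S(n)^{3/2}\tilde g(n)|^2\dd n.
\end{align*}
Hence $H$ is entire and $|H(x)|\leq Ck^{1/2}e^{Ck|x|-mk}$ on $\setC^3$.
For large $m_0$ this implies $|H(x)|\leq1$ for $|x|\leq\sqrt m$.

Next we scale. Fix a unit vector $e\in\setR^3$ and define for $z\in\setC$, $|z|\geq R_1$,
\begin{align*}
W_\pm(z):=z^{-1}\int_{B_R}G_{\pm kz}(e-y/z)\,g(y)\dd y.
\end{align*}
Here $G_\omega$ is extended to complex arguments by Lemma~\ref{lem:analytic} on $B_{1/2}(e)$.
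Its Taylor coefficients at $e$ are entire in $\omega$ and the series converges locally uniformly, so $W_\pm$ is holomorphic.
For real $z\geq R_1$ we have $W_\pm(z)=(G_{\pm k}*g)(ze)$.
In particular $W_+(z)=u(ze)$ for these $z$, and $W_+(z)-W_-(z)=H(ze)$ for all $|z|\geq R_1$.

Since $|kz||y/z|\leq kR$, the exponential factor in \eqref{eq:ext} does not depend on $z$.
Thus Lemma~\ref{lem:green} and \eqref{eq:apriori} yield
\begin{align*}
|W_\pm(z)|\leq e^{Ck}\ \text{ if }\pm\Im z\geq0,\qquad
|W_+(z)|\leq e^{Ck-ck|z|}\ \text{ if }|\arg z-\tfrac\pi2|\leq\tfrac\pi4.
\end{align*}
Therefore $|W_+|\leq e^{Ck}+1$ on the whole annulus $R_1\leq|z|\leq\sqrt m$, and $|W_+|\leq e^{Ck-ck\sqrt m}$ on a quarter of its outer circle.
The harmonic measure of this arc has the mean value $\frac14\log(r/R_1)/\log(\sqrt m/R_1)$ on $|z|=r$.
By Harnack's inequality it is at least $c/\log m$ on $2R_1\leq|z|\leq3R_1$.
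As $\log|W_+|$ is subharmonic, we get $\log|W_+|\leq Ck-ck\sqrt m/\log m$ there, which proves the claim for large $m_0$.
\end{proof}

\section{Propagation of smallness across surfaces}\label{sec:surface}

In this section Assumption~\ref{ass:smooth} holds.
We begin with a flat estimate.
For the symbol $\Gamma$ of a material, an orthogonal matrix $O$ and $\nu\in[0,1]$ let
\begin{align*}
q(\zeta):=\det\big(\Gamma(O\zeta)-\nu^2I\big).
\end{align*}
These polynomials have degree six and bounded coefficients, and their principal parts are at least $c|\xi|^6$ on $\setR^3$.
We write $x=(x',x_3)$.

\begin{lemma}\label{lem:flat}
There are $C,c_1>0$, independent of $O$ and $\nu$, with the following property.
Let $0<\delta\leq1$, $N\geq1$, $\lambda\in[-2,2]$ and $T:=40/(c_1\delta^6)$.
Then each $w\in C_c^\infty(\setR^3)$ with support in $\{|x_3|\leq1\}$ satisfies
\begin{align*}
|w(0)|\leq\frac{CN^4}{\delta^{18}}\bigg(\int_{|x'|_\infty\leq T}e^{N\lambda x_3+N\delta}\,|q(-i\nabla/N)w|\dd x+e^{-12N}\|w\|_{W^{6,1}}\bigg).
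\end{align*}
\end{lemma}
\begin{proof}
Let $\eta\in\setR^2$.
Among the seven numbers $\lambda+j\delta/6$, $j=0,\dots,6$, at least one has distance at least $\delta/12$ from the imaginary parts of all six roots of $q(\eta,\cdot)$.
Let $\lambda_\eta$ be the smallest such number.
It depends measurably on $\eta$.
We factorize $q(\eta,\cdot)$ if $|\eta|+|\xi_3|$ is below a fixed constant, and use ellipticity otherwise.
This gives $|q(\eta,\xi_3+i\lambda_\eta)|\geq c\delta^6(1+|\eta|+|\xi_3|)^6$ for real $\xi_3$.
Put $r:=c_1\delta^6$.
Since $|\nabla q(\zeta)|\leq C(1+|\zeta|)^5$, for small $c_1$ we also have
\begin{align}\label{eq:gap}
|q(\xi',\xi_3+i\lambda_\eta)|\geq c\delta^6(1+|\eta|+|\xi_3|)^6,\qquad\xi'\in\setC^2,\ |\xi'-\eta|_\infty\leq2r.
\end{align}

Let $\hat w(\zeta):=\int e^{-iNx\cdot\zeta}w(x)\dd x$ and $b:=20N/r^2$.
We insert the identity $1=\frac b\pi\int e^{-b(\xi'-\eta)\cdot(\xi'-\eta)}\dd\eta$ into the Fourier inversion formula and shift the $\xi_3$-contour separately for each $\eta$:
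\begin{align*}
w(0)=\frac{N^3b}{8\pi^4}\int_{\setR^2}\int_{\setR^3}e^{-b(\xi'-\eta)\cdot(\xi'-\eta)}\,\hat w(\zeta)\dd\xi\dd\eta,\qquad\zeta:=(\xi',\xi_3+i\lambda_\eta).
\end{align*}
We have $|\hat w(\zeta)|\leq Ce^{3N}(1+|\xi|)^{-4}\|w\|_{W^{4,1}}$.
So the region $|\xi'-\eta|_\infty>r$ contributes at most $CN^3e^{-17N}\|w\|_{W^{4,1}}$.
In the remaining region we write $\hat w=\hat F/q$ with $F:=q(-i\nabla/N)w$.
Its contribution is $\frac{N^3b}{8\pi^4}\int F(x)E(x)\dd x$, where
\begin{align*}
E(x):=\int_{\setR^2}\int_\setR\int_{|\xi'-\eta|_\infty\leq r}\frac{e^{-b(\xi'-\eta)\cdot(\xi'-\eta)}e^{-iNx\cdot\zeta}}{q(\zeta)}\dd\xi'\dd\xi_3\dd\eta.
\end{align*}
By \eqref{eq:gap} this integral converges absolutely, and $|E(x)|\leq C\delta^{-6}e^{N\lambda x_3+N\delta}$ for $|x_3|\leq1$.

Now let $|x'|_\infty>T$, say $|x_1|>T$.
By \eqref{eq:gap} we may replace the segment $[\eta_1-r,\eta_1+r]$ by the other three sides of the rectangle which extends to $\Im\xi_1=-\frac r2\sgn x_1$.
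The modulus of $e^{-b(\xi_1-\eta_1)^2-iNx_1\xi_1}$ is at most $e^{-3br^2/4}=e^{-15N}$ on the two short sides, and at most $e^{br^2/4-NTr/2}=e^{-15N}$ on the long side.
Hence $|E(x)|\leq C\delta^{-6}e^{-12N}$.
The claim follows from $\|F\|_{L^1}\leq C\|w\|_{W^{6,1}}$ and $b\leq CN\delta^{-12}$.
\end{proof}

Let $\Sigma$ be one of the surfaces of Assumption~\ref{ass:smooth} and $d:=\dist(\cdot,\Sigma)$.
For a side of $\Sigma$ which is occupied by a material $D$, let $U(t_1,t_2)$ be the set of points on this side with $t_1\leq d\leq t_2$.
With $\beta:=\alpha/30$ and $\tau\in\setR\setminus\{0\}$ we introduce the concave weight
\begin{align*}
\psi_\tau(t):=\tau t+(|\tau|t)^{1-\beta}-|\tau|t^{1+\beta}.
\end{align*}
The second term will absorb the powers of $N$ in Lemma~\ref{lem:flat}, and the third term the deviation of $\Sigma$ from its tangent planes.
Note that
\begin{align}\label{eq:psi}
|\psi_\tau(t)|\leq2|\tau|t,\qquad|\psi_\tau'(t)|\leq4|\tau|\qquad\text{for }1/|\tau|\leq t\leq1.
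\end{align}

\begin{lemma}\label{lem:max}
There are $K\geq1$ and $s_0>0$ with the following property.
Let $0<s_1\leq s_0$, $k\geq0$ and $|\tau|\geq\max(k,K/s_1)$, and let $(\cL_D-k^2)v=0$ on the side under consideration for $0<d<3s_1$.
Then the maximum of $|v|e^{-\psi_\tau(d)}$ over $U(1/|\tau|,2s_1)$ is attained in $U(1/|\tau|,K/|\tau|)\cup U(s_1,2s_1)$.
\end{lemma}
\begin{proof}
Write $\psi:=\psi_\tau$ and let $M$ be the maximum.
It suffices to show $|v(y^0)|e^{-\psi(s)}\leq M/2$ whenever $s:=d(y^0)\in[K/|\tau|,s_1]$.
Put
\begin{align*}
N:=|\tau|s\geq K,\qquad\delta:=N^{-2\beta}+s^{2\beta},\qquad\lambda:=-\frac{\psi(2s)}{2N}.
\end{align*}
For large $K$ and small $s_0$ we have $1/N\leq\delta\leq1/10$, and $|\lambda|\leq2$ by \eqref{eq:psi}.

The vector from a nearest point of $\Sigma$ to $y^0$ is normal to $\Sigma$.
We use coordinates $y=y^0+sOx$ in which this vector points in the $x_3$-direction, so that the tangent plane is $x_3=-1$.
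Consider the box $|x'|_\infty\leq T+2$, $|x_3|\leq1-3\delta$.
Its diameter in the variable $y$ is at most $CTs\leq Cs^{1-12\beta}$, which is small.
Within a fixed multiple of this distance $\Sigma$ is a graph over the tangent plane.
In the variable $x$ the height of the graph is at most $CT^{1+\alpha}s^\alpha\leq C\delta^{-12}s^\alpha\leq Cs^{6\beta}\leq\delta$.
Hence
\begin{align}\label{eq:depth}
|d(y)/s-(1+x_3)|\leq\delta\quad\text{in the box},
\end{align}
and the box lies in $U(1/|\tau|,2s)$.

Each component of $v$ solves $q(-i\nabla_x/N)v=0$ with $\nu=ks/N\leq1$.
Let $w:=\chi_1(x')\chi_2(x_3)v$.
Here $\chi_1$ equals $1$ near $\{|x'|_\infty\leq T\}$, is supported in $\{|x'|_\infty\leq T+1\}$ and has bounded derivatives.
The function $\chi_2$ equals $1$ for $|x_3|\leq1-5\delta$, vanishes for $|x_3|\geq1-4\delta$ and has $j$-th derivative $O(\delta^{-j})$.
By \eqref{eq:interior}, the $x$-derivatives of $v$ up to order six at a point of the support of $w$ are bounded by $CN^6$ times the supremum of $|v|$ on the $\delta$-ball around that point.
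Since $T\leq CN^6$, \eqref{eq:psi} gives $\|w\|_{W^{6,1}}\leq CN^Ce^{4N}M$.

For $|x'|_\infty\leq T$ the function $q(-i\nabla/N)w$ vanishes unless $1-5\delta\leq|x_3|\leq1-4\delta$.
By \eqref{eq:psi} and \eqref{eq:depth}, on the $\delta$-neighborhoods of these two layers we have
\begin{align*}
\psi(d)&\leq C\delta N,& N\lambda x_3&\leq\tfrac12\psi(2s)+C\delta N&&\text{near }x_3=-1,\\
\psi(d)&\leq\psi(2s)+C\delta N,& N\lambda x_3&\leq-\tfrac12\psi(2s)+C\delta N&&\text{near }x_3=1.
\end{align*}
Moreover $e^{-12N}e^{4N}\leq e^{\psi(2s)/2}$.
Thus Lemma~\ref{lem:flat} yields
\begin{align*}
|v(y^0)|\leq CN^C\exp\big(\tfrac12\psi(2s)+CN^{1-2\beta}+CNs^{2\beta}\big)M,
\end{align*}
with $C$ independent of $K$ and $s_0$.
On the other hand
\begin{align*}
\psi(s)-\tfrac12\psi(2s)=(1-2^{-\beta})N^{1-\beta}+(2^\beta-1)Ns^\beta.
\end{align*}
If $K$ is large and $s_0$ is small, this exceeds $\log(2CN^C)+CN^{1-2\beta}+CNs^{2\beta}$.
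\end{proof}

We fix $K$ and $s_1$ which are admissible for all surfaces and sides.
We take $s_1$ so small that $(2s_1)^\beta\leq1/4$ and that the sets $\{d<3s_1\}$ of the different surfaces are disjoint and contained in $B_{R-2}$.

Consider a sequence of normalized solutions $(k_n,f_n,u_n)$.
We call a sequence of numbers $t_n\geq0$ \emph{negligible} if $k_n^{-1}\log t_n\to-\infty$.
This property is preserved under finite sums, positive powers and multiplication by $e^{Ck_n}$.
We say that a material $D$ is \emph{quiet} if $\sup_Z|v_n|$ is negligible for each compact set $Z\subset D$.

\begin{lemma}\label{lem:cross}
Let $\|f_n\|$ be negligible, and let the material on one side of $\Sigma$ be quiet.
Then $\|u_n\|_{L^2(\Omega\cap\{d<s_1/8\})}$ is negligible.
\end{lemma}
\begin{proof}
We drop the index $n$ and take it large.
We mark the quiet side by $+$ and the other side by $-$.
If $\Sigma\subset\partial\Omega$, statements about the side $-$ are void.
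By assumption and \eqref{eq:apriori} there are $m\to\infty$ such that $\|f\|$, $\|u-v\|_{L^\infty}$ and $\sup_{U_+(s_1,2s_1)}|v|$ are at most $e^{-mk}$.
Put
\begin{align*}
\Lambda:=m^{1/4},\qquad\sigma:=\Lambda k,\qquad\tau:=\Lambda\sigma,\qquad h:=1/\sigma,
\end{align*}
and
\begin{align*}
A:=\max\Big\{e^{-\sigma s_1/2},\ \max_{x\in\Sigma}h^{-3/2}\|u\|_{L^2(\Omega\cap B_{2Kh}(x))}\Big\}.
\end{align*}
Then $h\to0$, and $e^{C\tau-mk}/A\to0$ for every $C$.

On the side $-$ we apply Lemma~\ref{lem:max} with the weight $\psi_\sigma$, which satisfies $\psi_\sigma(t)\geq\frac34\sigma t$ for $t\leq2s_1$.
By \eqref{eq:interior} we have $|v|\leq CA$ on $U_-(h,Kh)$, and $|v|e^{-\psi_\sigma(d)}\leq Ck^{3/2}e^{-3\sigma s_1/4}\leq A$ on $U_-(s_1,2s_1)$.
Hence
\begin{align}\label{eq:minus}
|v|\leq CAe^{2\sigma d}\qquad\text{on }U_-(h,2s_1).
\end{align}
On the side $+$ we use the weight $\psi_{-\tau}$.
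By \eqref{eq:interior} and \eqref{eq:psi}, $|v|e^{-\psi_{-\tau}(d)}$ is at most $C\Lambda^{3/2}A$ on $U_+(1/\tau,K/\tau)$ and at most $e^{4\tau s_1-mk}\leq A$ on $U_+(s_1,2s_1)$.
So $|v|\leq C\Lambda^{3/2}A\exp(-\tau d+(\tau d)^{1-\beta})$ on $U_+(1/\tau,2s_1)$.
For $d\geq\Lambda^{-1/2}h$ we have $\tau d\geq\Lambda^{1/2}$, and therefore
\begin{align}\label{eq:plus}
\sup\big\{|v(y)|/A\colon y\in U_+(\Lambda^{-1/2}h,2s_1)\big\}\to0.
\end{align}

We claim that $A=e^{-\sigma s_1/2}$ for large $n$.
Otherwise, along a subsequence, there are $x_n\in\Sigma$ such that $w_n(y):=u(x_n+hy)/A$ has $L^2$-norm one on $B_{2K}$.
Here and below, balls are intersected with the rescaled domain.
Fix $\rho>0$.
The points of $B_{\rho h}(x_n)$ with $d\leq h$ are covered by a bounded number of balls $B_{2Kh}(x)$ with $x\in\Sigma$.
Together with \eqref{eq:minus} and \eqref{eq:plus} this shows that $w_n$ is bounded in $L^2(B_\rho)$.
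Since $\rho$ is arbitrary and $h^{-1/2}\|f\|/A\to0$, \eqref{eq:cacc} shows that $w_n$ is bounded in $H^1(B_\rho)$ and in $L^6(B_\rho)$.
The rescaled layer $\{d\leq\Lambda^{-1/2}h\}$ has measure $O(\Lambda^{-1/2})$ in $B_\rho$.
By H\"older's inequality and \eqref{eq:plus}, the $L^2$-norm of $w_n$ on the $+$ side of $B_\rho$ tends to zero.

If $\Sigma\subset\partial\Omega$, this contradicts the normalization.
If $\Sigma$ is an interface, we pass to a subsequence such that $x_n$ converges and $w_n\to w$ weakly in $H^1_{\rm loc}(\setR^3)$ and strongly in $L^2_{\rm loc}(\setR^3)$.
The rescaled stiffness tensors converge boundedly and almost everywhere to a tensor $\sC_\infty$ which equals $\sC_+$ and $\sC_-$ on two complementary half-spaces.
As $kh\to0$, we obtain $\div\sC_\infty\epsilon(w)=0$ in $\setR^3$.
But $w$ vanishes on the half-space $+$, so that $\sC_\infty\epsilon(w)=\sC_-\epsilon(w)$ almost everywhere.
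Thus $w$ solves a constant coefficient system in $\setR^3$ and is analytic.
Hence $w=0$, which again contradicts the normalization.

The claim and a covering of $\Sigma$ by $O(h^{-2})$ balls give $\|u\|_{L^2(\Omega\cap\{d\leq h\})}\leq Ce^{-\sigma s_1/2}$.
By \eqref{eq:minus} and \eqref{eq:plus} we have $|u|\leq Ce^{-\sigma s_1/4}$ for $h\leq d\leq s_1/8$.
Both bounds are negligible, because $\sigma/k\to\infty$.
\end{proof}

\section{The resonance-free region}\label{sec:main}

\begin{lemma}\label{lem:real}
Let Assumption~\ref{ass:smooth} or \ref{ass:lip} hold.
There are $C$ and $p\geq1$, with $p=1$ under Assumption~\ref{ass:smooth}, such that every outgoing solution of \eqref{eq:pde} with $\omega=k\geq k_0$ satisfies $\|u\|_{L^2(\Omega_R)}\leq e^{Ck^p}\|f\|$.
\end{lemma}
\begin{proof}
Let Assumption~\ref{ass:smooth} hold and suppose that the estimate fails for $p=1$.
Then there is a sequence of normalized solutions with $\|f_n\|$ negligible.
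By \eqref{eq:interior} and \eqref{eq:apriori}, $|v_n|\leq e^{Ck_n}$ on each compact subset of a material.
So \eqref{eq:three}, applied along finitely many chains of balls, shows that a material is quiet as soon as $\sup|v_n|$ is negligible on one ball in it.

By Lemma~\ref{lem:rellich} and \eqref{eq:apriori} the material $D_0$ is quiet.
By Lemma~\ref{lem:cross} and \eqref{eq:interior}, a material which shares an interface with a quiet material is quiet.
Since $\Omega$ is connected, all materials are quiet.
Lemma~\ref{lem:cross} now applies to every surface, and the rest of $\Omega_R$ is contained in compact subsets of the materials.
Thus $\|u_n\|_{L^2(\Omega_R)}$ is negligible, in contradiction to the normalization.

Let Assumption~\ref{ass:lip} hold, and consider a normalized solution with $\|f\|\leq e^{-2mk}$, where $m\geq m_0$ and $m_0$ is large.
By \eqref{eq:cacc} and H\"older's inequality, the $L^2$-norm of $u$ on $\{\dist(\cdot,\partial\Omega)<\eta\}$ is at most $Ck\eta^{1/3}$ for small $\eta$.
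This is at most $1/2$ for $\eta:=ck^{-3}$.
Hence $|v(x_0)|\geq c$ at some $x_0\in\Omega_R$ with $\dist(x_0,\partial\Omega)\geq\eta$.
By the interior cone condition there is a chain of balls $B_{r_j}(x_j)$, $0\leq j\leq j_*\leq C\log(2+k)$, in a fixed bounded set, with
\begin{align*}
r_j\geq c\eta,\qquad B_{4r_j}(x_j)\subset\Omega,\qquad B_{r_j}(x_j)\subset B_{2r_{j+1}}(x_{j+1}),
\end{align*}
whose last ball lies in $\{2R_1\leq|x|\leq3R_1\}$.
On $B_{3r_j}(x_j)$ we have $|v|\leq e^{Ck}$ by \eqref{eq:interior}.
For $M_j:=\sup_{B_{r_j}(x_j)}|v|$, \eqref{eq:three} therefore gives $M_j\leq e^{Ck}M_{j+1}^\kappa$.
Thus $M_{j_*}\geq\exp(-Ck\kappa^{-j_*})\geq\exp(-Ck^{p_1})$ for some $p_1\geq1$.
On the other hand $M_{j_*}\leq2e^{-m^{1/3}k}$ by Lemma~\ref{lem:rellich} and \eqref{eq:apriori}.
So $m\leq Ck^{3p_1}$, and the claim holds with $p=3p_1+1$.
\end{proof}

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass:smooth} hold.
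Then there is $C>0$ such that the region
\begin{align*}
|\Im\omega|\leq e^{-C(1+|\Re\omega|)}
\end{align*}
contains no resonance, and $\|\cR(\omega)\|_{L^2(\Omega_R)\to L^2(\Omega_R)}\leq e^{C(1+|\omega|)}$ in this region.
Under Assumption~\ref{ass:lip} there is $p\geq1$ such that the same holds with $(1+|\Re\omega|)^p$ and $(1+|\omega|)^p$ in the exponents.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:cont} we can choose $k_0$ such that there is no pole with $|\omega|\leq k_0$.
By Lemma~\ref{lem:real} and complex conjugation there is then no real resonance, and $\|\cR(k)\|\leq e^{C(1+|k|)^p}$ for all $k\in\setR$.
By \eqref{eq:cacc} a bound of the same form holds for $Q\cR(k)$.
From \eqref{eq:Gbound} and interior estimates we get $\|\cR_0(\omega)\|_{L^2\to H^1}\leq C(1+|\omega|)^2$ for $|\Im\omega|\leq2$, and Cauchy's formula bounds the derivative for $|\Im\omega|\leq1$.
Thus the operators in \eqref{eq:vodev} with $\mu=k$ satisfy
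\begin{align*}
\|\cK\|+\|Y\|\leq e^{C'(1+|k|)^p}|\omega-k|\qquad\text{for }|\omega-k|\leq1.
\end{align*}
Wherever the right hand side is at most $1/2$, the formula $\cR(\omega)=(\cR(k)+\theta Y)(I+\cK)^{-1}$ shows that $\cR$ has no pole and that $\|\cR(\omega)\|\leq2\|\cR(k)\|+1$.
\end{proof}

The passage to the time domain follows \cite{Burq}.
For data $u_0,u_1$ let $u(t):=\cos(t\sqrt\cL)u_0+\cL^{-1/2}\sin(t\sqrt\cL)u_1$ be the solution of the elastic wave equation.

\begin{corollary}\label{cor:decay}
Let $p=1$ under Assumption~\ref{ass:smooth}, and let $p$ be as in Theorem~\ref{thm:main} under Assumption~\ref{ass:lip}.
For each $\ell>0$ there is $C_\ell$ such that for all $u_0,u_1$ which vanish outside $\Omega_R$ and all $t\geq0$
\begin{align*}
\|\partial_tu(t)\|_{L^2(\Omega_{R-1})}+\|\nabla u(t)\|_{L^2(\Omega_{R-1})}\leq\frac{C_\ell X_\ell}{(\log(2+t))^{\ell/p}},
\end{align*}
where $X_\ell:=\|(1+\cL)^{(\ell+1)/2}u_0\|+\|(1+\cL)^{\ell/2}u_1\|$.
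\end{corollary}
\begin{proof}
Let $\chi\in C_c^\infty(-2,2)$ be even with $\chi=1$ on $[-1,1]$, let $\lambda\geq1$, and put $u^\flat:=\chi(\sqrt\cL/\lambda)u$.
By the spectral theorem and Korn's inequality, $u-u^\flat$ contributes at most $C\lambda^{-\ell}X_\ell$.
Since $\cR$ is holomorphic near $\setR$, Stone's formula shows that for even $F\in C_c^\infty(\setR)$ the compression of $F(\sqrt\cL)$ to $L^2(\Omega_R)$ is $\frac1{\pi i}\int_\setR kF(k)\cR(k)\dd k$.
For $u^\flat$, $\partial_tu^\flat$ and $\cL u^\flat$, the functions $kF(k)$ are sums of terms $e^{\pm itk}\chi(k/\lambda)k^j$ with $0\leq j\leq3$.
We integrate by parts once and bound $\cR'(k)$ by Theorem~\ref{thm:main} and Cauchy's formula.
It follows that these three functions have norm at most $t^{-1}e^{C\lambda^p}X_0$ in $L^2(\Omega_R)$.
By \eqref{eq:cacc} the same holds for $\nabla u^\flat$ in $L^2(\Omega_{R-1})$.
For large $t$ we choose $\lambda^p=\log t/(2C)$, and for bounded $t$ we use conservation of energy.
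\end{proof}

\section{Convergence of the truncated complex scaling}\label{sec:pml}

We return to the numerical method and show that the layer can be chosen independently of the frequency.
For the Helmholtz equation this was proved in \cite{GLS}.

\begin{assumption}\label{ass:phi}
The function $\phi\in C^\infty([0,\infty);\setR)$ vanishes on $[0,2R]$, equals a constant $\phi_0>0$ on some interval $[R_2,\infty)$, and satisfies $\sup_r(|\phi(r)|+r|\phi'(r)|)\leq\varepsilon_0$.
\end{assumption}

Let $\tilde x:=e^{i\phi(|x|)}x$ and $J:=\partial\tilde x/\partial x$.
We introduce the symmetric bilinear form
\begin{align*}
b(u,u'):=\int_\Omega\big(\sC(\nabla uJ^{-1}):(\nabla u'J^{-1})-k^2\varrho\,u\cdot u'\big)\det J\dd x.
\end{align*}
With $V_\rho:=\{u\in V\colon u=0\text{ for }|x|\geq\rho\}$ the PML problem is to
\begin{align}\label{eq:pml}
\text{find }u_\rho\in V_\rho\text{ such that}\quad b(u_\rho,u')=\int_\Omega\varrho f\cdot u'\dd x\quad\text{for all }u'\in V_\rho.
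\end{align}

\begin{theorem}\label{thm:pml}
Let Assumption~\ref{ass:smooth} hold.
There is $\varepsilon_0>0$ such that for each $\phi$ as in Assumption~\ref{ass:phi} and each $k_0>0$ there are $\rho_0,c>0$ with the following property.
For all $k\geq k_0$, $\rho\geq\rho_0$ and $f\in L^2(\Omega_R)$, problem \eqref{eq:pml} has a unique solution, and
\begin{align*}
\|u_\rho-\cR(k)f\|_{L^2(\Omega_R)}\leq e^{-ck\rho}\|f\|.
\end{align*}
\end{theorem}
\begin{proof}
Constants may now depend on $\phi$, but not on $\rho$.
Since $|J-I|\leq C\varepsilon_0$, Korn's inequality gives a G\aa rding inequality for $b(u,\overline u)$ if $\varepsilon_0$ is small.
So \eqref{eq:pml} is a Fredholm problem of index zero.

\emph{The scaled kernel.}
By Lemma~\ref{lem:analytic}, $G_\omega$ extends holomorphically to the union of the complex balls of radius $c_0|x|/2$ around the points $x\in\setR^3\setminus\{0\}$.
The extensions agree, because two such balls which meet have a real open set in common.
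Let $\tilde\cL_0$ arise from $\cL_0$ by replacing $\nabla$ with $J^{-\top}\nabla$.
We claim that
\begin{align}\label{eq:rep}
w(x)=\int G_k(\tilde x-\tilde y)\big[(\tilde\cL_0-k^2)w\big](y)\det J(y)\dd y,\qquad w\in C_c^\infty(\setR^3;\setC^3).
\end{align}
As in \cite{BPT,Halla} we replace $\tilde x$ by $e^{t\phi(|x|)}x$ with $|t|<2$.
Then $\tilde x-\tilde y$ differs from $x-y$ by at most $C\varepsilon_0|x-y|$, so the right hand side is defined and holomorphic in $t$.
For real $t$ the formula is a change of variables.
Hence it holds for $t=i$.

By \eqref{eq:ext} and \eqref{eq:Gbound} the kernel is at most $e^{Ck}$ if $x$ and $y$ lie in a fixed ball and $|x-y|\geq1$.
If $|x|\leq R_2+1$ and $|y|$ is large, the scaling relation of Lemma~\ref{lem:green} continues to
\begin{align*}
G_k(\tilde x-\tilde y)=e^{-i\phi_0}G_{ke^{i\phi_0}}(e^{-i\phi_0}\tilde x-y).
\end{align*}
By \eqref{eq:ext} and \eqref{eq:Gdecay}, the kernel and its first derivatives are then at most $e^{Ck-ck|y|}$.

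Let $u$ be the outgoing solution with source $f$, and $g=\theta f+Qu$.
We put $\tilde u:=u$ in $\Omega_{2R}$ and $\tilde u(x):=\int G_k(\tilde x-y)g(y)\dd y$ for $|x|>R$.
By the chain rule and the Piola identity, $b(\tilde u,u')=\int\varrho f\cdot u'\dd x$ for all $u'\in V$ of bounded support.
Theorem~\ref{thm:main} gives $\|g\|\leq e^{Ck}\|f\|$.
Since $G_k$ is even, we obtain for large $\rho$
\begin{align}\label{eq:tail}
\|\tilde u\|_{H^1(\{\rho-2<|x|<\rho\})}\leq e^{Ck-ck\rho}\|f\|.
\end{align}

\emph{Stability.}
Let $w\in V_\rho$ satisfy $b(w,\cdot)=F$ on $V_\rho$, where the functional $F\in V_\rho'$ vanishes on functions supported in $B_{\rho-1}$.
Put
\begin{align*}
a_1:=\|w\|_{L^2(\Omega_R)},\quad a_2:=\|w\|_{L^2(\{R<|x|<R_2+1\})},\quad a_3:=\|w\|_{H^1(\{|x|>R_2+1\})}.
\end{align*}
All cut-offs below have derivatives bounded independently of $\rho$.
Let $\chi\in C_c^\infty(B_{\rho-1})$ equal $1$ on $B_{\rho-2}$.
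For any source $f$ we have $\int\varrho f\cdot w\dd x=b(\tilde u,\chi w)-b(w,\chi\tilde u)$, and in this difference only terms containing $\nabla\chi$ remain.
So \eqref{eq:tail} and duality give
\begin{align*}
a_1\leq e^{Ck-ck\rho}a_3.
\end{align*}
Next, $\theta\chi w$ is smooth by elliptic regularity, and $(\tilde\cL_0-k^2)(\theta\chi w)=Qw+[\tilde\cL_0,\chi]w$.
By \eqref{eq:rep}, the kernel bounds and \eqref{eq:cacc},
\begin{align*}
a_2\leq e^{Ck}a_1+e^{Ck-ck\rho}a_3.
\end{align*}
Finally let $\chi_1$ vanish on $B_{R_2}$ and equal $1$ outside $B_{R_2+1}$, and put $w_1:=\chi_1w$.
On the support of $w_1$ we have $J=e^{i\phi_0}I$, and thus
\begin{align*}
\Re\big(ie^{-2i\phi_0}b(w_1,\overline{w_1})\big)=\sin\phi_0\,\big(a(w_1,w_1)+k^2\|w_1\|^2\big)\geq c\|w_1\|_{H^1}^2.
\end{align*}
The product rule gives $b(w_1,\overline{w_1})=F(\chi_1\overline{w_1})+O(a_2\|w_1\|_{H^1}+a_2^2)$.
Hence $a_3\leq C(a_2+\|F\|)$.
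For $\rho\geq\rho_0$, with $\rho_0$ independent of $k\geq k_0$, the three estimates combine to
\begin{align*}
a_1+a_2+a_3\leq C\|F\|.
\end{align*}

\emph{Conclusion.}
The case $F=0$ gives uniqueness, and hence existence.
Let $\chi_2\in C_c^\infty(B_\rho)$ equal $1$ on $B_{\rho-1}$.
Then $w:=u_\rho-\chi_2\tilde u$ satisfies $b(w,\cdot)=b((1-\chi_2)\tilde u,\cdot)=:F$, and $\|F\|\leq e^{Ck-ck\rho}\|f\|$ by \eqref{eq:tail}.
The claim follows after enlarging $\rho_0$ and reducing $c$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that in piecewise homogeneous elastic media no degree of anisotropy lets resonances approach the real axis faster than exponentially.
This gives logarithmic decay of the local energy and a radial PML whose size does not depend on the frequency.
The proofs use the stiffness tensors only through the positivity of $\Gamma$, Korn's inequality and the absence of decaying fields of zero energy.
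Applied to three uncoupled copies, they also cover the scalar equation $-\div\varsigma\nabla u-\omega^2u=0$ of \cite{Halla} with piecewise constant anisotropic $\varsigma$.
We do not know whether $p=1$ is possible for all Lipschitz obstacles.
Interfaces which meet each other or the boundary, coefficients which vary within a material, and the discretization of \eqref{eq:pml} are not treated here.

\end{document}
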